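# Data-Efficient Quantum Noise Modeling with Guaranteed Extrapolation

Claude

*Autonomous unpublished manuscript*

## Abstract

Noise models fitted to small circuits have been observed to predict larger ones. Rigorous methods for learning such models, however, assume Pauli noise or trusted operations, or have exponential cost. We prove that small circuits suffice for a broad class of $n$-qubit processors in which no operation is trusted. Gates, preparation, and readout may have arbitrary invertible local errors. All three may also suffer from instruction-dependent crosstalk, whose strength $\eta$ must lie below a small constant independent of $n$. From $(nD/\varepsilon)^{2+O(1/\ln(1/\eta))}$ shots of random single-layer circuits, a polynomial-time algorithm builds one model that predicts the full output distribution of every depth-$D$ circuit within total variation distance $\varepsilon$. With $O(n)$ times as many shots, training circuits on $O(1+\ln(nD/\varepsilon)/\ln(1/\eta))$ qubits suffice. Lower bounds show that this width is optimal up to a constant factor. For shallow training circuits, so is the excess of the shot exponent over 2.

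## I. Introduction

Compilers and error-mitigation protocols use a noise model to decide how a circuit should be run. The model is useful only if it remains accurate on circuits that were not used to build it. These are usually wider and deeper than the calibration circuits.

Ji, Roth, Kreplin, Polian, and Wilhelm [1] gave experimental evidence that such extrapolation is possible. They fitted a 20-parameter model to circuits on 4–6 qubits. On circuits with 7–9 qubits, it reduced the Hellinger distance to hardware data by up to 65% relative to the vendor model. Their fit is repeated for each algorithm family and has no error guarantee. They leave open larger systems, transfer between algorithms, and longer-range readout correlations. Later fits of more flexible models are also validated empirically [2].

Rigorous approaches face other restrictions. Gate set tomography (GST) treats all operations as unknown, but its cost is exponential in $n$ [3,4]. Efficient self-consistent learning is available for Pauli noise with noiseless single-qubit gates [5]. Linearized GST handles sparse coherent crosstalk, but its first-order approximation leaves an error that more shots do not remove [6]. Global channels can in some cases be assembled from local tomography [7], and local Lindbladians can be learned efficiently with ideal state preparation and measurement (SPAM) [8–10]. The most recent results allow unknown SPAM errors, but they trust single-qubit gates and estimate gauge-invariant parameters [11,12].

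Here we learn general weak crosstalk with no trusted operation, and we bound the error of the entire $n$-bit output distribution. To our knowledge, this is the first such guarantee with polynomial cost (Table I). Theorem 1 bounds the prediction error on every circuit by the Hellinger error on small circuits. Theorem 2 gives the learning algorithm. Theorem 3 gives the lower bounds.

**Table I.** Comparison with the closest approaches.

| Approach | Noise | Trusted operations | Result |
|---|---|---|---|
| Parameter fit [1] | 20-parameter ansatz | Initial state | Empirical extrapolation |
| GST [3,4] | General Markovian | None | Exponential cost |
| Gate set Pauli learning [5] | Pauli | Single-qubit gates | All learnable parameters |
| Linearized GST [6] | Sparse | None | First-order estimates |
| SPAM-robust learning [11] | Local Lindbladian | Single-qubit gates | Gauge-invariant coefficients |
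| This work | Local errors and weak crosstalk | None | All output distributions, polynomial cost |

Several ingredients are known. The prediction formula is that of linear-inversion GST [4,13], and cumulant approximations of readout matrices appear in Ref. [14]. We use the cluster expansion [15,16] with weights in a commutative algebra, as in Ref. [17], and truncate series as in Ref. [18]. The lower bounds combine entanglement-enhanced phase estimation [19] with Assouad's method [20].

The new step is a stability argument. Linear-inversion GST inverts a matrix whose condition number is exponential in $n$. We adapt Dobrushin's induction [21] to noncommuting weights and show that errors in the *cumulants* of this matrix nevertheless accumulate only linearly.

Section II defines the noise model and the estimator and analyzes their scaling. Section III proves the three theorems, and Sec. IV discusses their limits. The Appendix contains the remaining proofs.

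## II. Theoretical Framework and Methodology

The qubits $V$ are the $n$ vertices of a known connected graph of maximum degree $\Delta\ge2$. Its edges include the couplers and any other pairs that may interact. The *span* $h(S)$ of a set $S$ is the size of the smallest connected set containing it. At most $(e\Delta)^j$ connected sets of size $j$ contain a given vertex $v$ [22]. Hence at most $(2e\Delta)^k$ sets $S\ni v$ have $h(S)\le k$.

A *map* is a linear map on operators, extended by the identity $1$ to qubits on which it does not act. For $O(\rho)=\sum_{P,Q}\chi_{PQ}P\rho Q$, with Pauli strings $P,Q$, and for $z\ge1$, put

$$
|O|_z=\sum_{P,Q}|\chi_{PQ}|\,z^{|\operatorname{supp}P\cup\operatorname{supp}Q|},\qquad |O|=|O|_1 .
$$

These norms are submultiplicative, nondecreasing in $z$, and at least the diamond norm $\|O\|_\diamond$. A map on $S$ obeys $|O|_z\le z^{|S|}|O|$.

We use the total variation distance $D_{TV}=\frac12\|p-p'\|_1$ and the Hellinger distance $D_H=(1-\sum_y\sqrt{p_yp'_y})^{1/2}$. They satisfy $D_H^2\le D_{TV}\le\sqrt2D_H$.

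### A. Baseline noise model

#### 1. Gate errors

A *physical layer* $\ell$ applies gates from a finite set to disjoint vertices and edges. Idling counts as a gate, so the supports partition $V$ into *blocks*. The gate on block $b$ is implemented by an unknown channel $\mathcal G_b$, which may vary with location.

To cover variational circuits, we also allow *virtual layers*. These apply exact $Z$ rotations by arbitrary angles, and their blocks are single qubits. The empty layer $\ell=0$ has all angles zero. On a device without virtual gates, only this empty layer is kept, and the upper bounds are unchanged.

#### 2. Preparation and readout errors

Each qubit can be asked to start in a state $\rho_a$, $a\in\{0,1,+,+i\}$, and to be read out in a basis $\beta\in\{X,Y,Z\}$. The noisy pulses that select $a$ and $\beta$ count as part of SPAM. Their time slots are present in every circuit.

The four states form an operator basis, so the actual states are $A_v(\rho_a)$ for some map $A_v$. Define the trace-preserving map $B_v$ so that $\operatorname{Tr}[\beta B_v(\rho)]$ is the actual mean of the $\pm1$ outcome. For a constant $\mu\ge2$ we assume

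$$
|A_v^{\pm1}|,\ |B_v^{\pm1}|,\ |\mathcal G_b^{\pm1}|\le\mu . \tag{1}
$$

These errors need not be small, unital, or stochastic.

### B. Noise model with crosstalk

We insert a crosstalk map $\mathcal N_a^{\rm prep}$ after preparation, $\mathcal N_\ell$ after each physical layer, and $\mathcal N^{\rm ro}_\beta$ before readout. A layer thus acts as $\Lambda_\ell=\mathcal N_\ell\bigotimes_b\mathcal G_b$, with $\mathcal N_\ell=1$ for virtual layers.

**Definition.** A device is *$\eta$-weak* if Eq. (1) holds, its complete preparations, layers, and measurements are physical, and each crosstalk map is a time-ordered exponential

$$
\mathcal N=\mathcal T\exp\int_0^1\sum_W\mathcal L_W(t)\,dt,\qquad \|\mathcal L_W(t)\|_\diamond\le\eta^{|W|}. \tag{2}
$$

Here $W$ runs over nonempty connected sets. The map $\mathcal L_W(t)$ acts on $W$, has traceless outputs, and is piecewise continuous in $t$. It may depend arbitrarily on the instructions of its own stage that touch $W$ (states, gates, or bases), but on no others.

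A trace-preserving map within diamond distance $p\le1/2$ of the identity has a logarithm of norm at most $2p$. Any constant-depth circuit of such maps on connected sets of at most $r$ qubits therefore has the form (2) with $\eta=O(p^{1/r})$. The class thus allows spectator errors, residual $ZZ$ couplings, correlated initialization, and correlated readout. In the model of Ref. [1], gate errors belong to the baseline, and only the pairwise readout correlations count as crosstalk.

For a Pauli string $P$, let $\beta(P)$ be the basis string obtained by replacing each identity with $Z$. Define $n$-qubit maps $A$ and $B$ by

$$
A(\rho_a)=\mathcal N_a^{\rm prep}\Big(\bigotimes_vA_v(\rho_{a_v})\Big),\qquad
\operatorname{Tr}[PB(\rho)]=\operatorname{Tr}\Big[P\Big(\bigotimes_vB_v\Big)\mathcal N^{\rm ro}_{\beta(P)}(\rho)\Big].
$$

All strings in $\{I,Z\}^n$ use the same basis. Hence $\langle y|B(\cdot)|y\rangle$ is the actual computational-basis measurement, and

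$$
\sum_y|\langle y|B(\rho)|y\rangle|\le\|\rho\|_1 \tag{3}
$$

for every operator $\rho$. A circuit $C=(\ell_1,\dots,\ell_D)$ of depth $D$ with all-zero input $\rho_0$ has output distribution

$$
p_C(y)=\langle y|B\Lambda_{\ell_D}\cdots\Lambda_{\ell_1}A(\rho_0)|y\rangle .
$$

We use the constants

$$
w=256\mu^2,\qquad J=10^6\mu^5\Delta,\qquad \zeta=(4e\Delta\eta)^{1/(2\Delta+2)},\qquad \lambda=J\zeta .
$$

**All upper bounds assume $\lambda\le1/16$.** This is a threshold on $\eta$ that depends only on $\Delta$ and $\mu$. Below it, $\ln(1/\lambda)=\Theta(\ln(1/\eta))$.

### C. Model estimation

#### 1. Training circuits

A training circuit has one layer. Each qubit receives a *setting* consisting of a state, a gate label, and a basis.

In a physical layer, a label names a single-qubit gate, or a two-qubit gate together with a partner and a role. A two-qubit gate is executed if both labels agree, and a qubit whose request is unmatched idles. In a virtual layer, the label is an angle in $\{0,\pi/2,\pi\}$. Let $q$ bound the number of labels per qubit.

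A *patch* $S$ of a layer $\ell$ is a union of its blocks. On $S$, prepare $\rho_a$, apply the gates of $\ell$, and measure in the basis $\beta(P)$. Let $t^S_\ell(P,a)$ be the mean product of the outcomes on $\operatorname{supp}P$. We call these numbers the *table* of $S$. The settings outside $S$ follow one of two designs.

- In the **small-circuit design**, the other qubits start in $0$, receive no gate, and have basis $Z$. Their outcomes are ignored.
- In the **random design**, their settings are independent and uniform. All tables can then be estimated from one data set of random single-layer circuits, by selecting the shots with the required settings on $S$.

A table depends on $\ell$ only through its type and its gates on $S$. Three angles suffice for virtual layers because the rotation channel obeys

$$
\mathcal R_\phi=\tfrac{1+\cos\phi-\sin\phi}{2}\mathcal R_0+\sin\phi\,\mathcal R_{\pi/2}+\tfrac{1-\cos\phi-\sin\phi}{2}\mathcal R_\pi .
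$$

Tables at other angles follow by linearity, with errors enlarged by at most $3^{|S|}$.

#### 2. Cumulants and prediction

Each table defines a map $F^S_\ell$ on $S$ through $\operatorname{Tr}[PF^S_\ell(\rho_a)]=t_\ell^S(P,a)$, with $F_\ell^\emptyset=1$. For the whole device, $F_\ell:=F^V_\ell=B\Lambda_\ell A$. We show below that $F_0=BA$ is invertible. The unknown SPAM maps then cancel in

$$
p_C(y)=\langle y|F_{\ell_D}F_0^{-1}F_{\ell_{D-1}}\cdots F_0^{-1}F_{\ell_1}(\rho_0)|y\rangle . \tag{4}
$$

Define the cumulants $c_T$ of the layer by

$$
F^S_\ell=\sum_{\pi}\bigotimes_{T\in\pi}c_T, \tag{5}
$$

where $\pi$ runs over partitions of $S$ into nonempty patches. Fixing a block $b\subseteq S$ gives the recursion $F_\ell^S=\sum_{b\subseteq T\subseteq S}c_T\otimes F_\ell^{S\setminus T}$. It determines $c_S$ in time $e^{O(|S|)}$.

Given a cutoff $k\ge2$, the estimator proceeds as follows.

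1. Estimate the tables of all patches of span at most $k$.
2. Compute their cumulants $\hat c_S$, and set $\hat c_S=0$ when $h(S)>k$.
3. Define $\hat F_\ell$ by Eq. (5) with $S=V$, and define $\hat p_C$ by Eq. (4).

The data are *$\alpha$-accurate* if every table entry estimated in step 1 has error at most $\alpha$.

### D. Scalability analysis

If the only crosstalk is readout correlation within disjoint pairs, as in Ref. [1], then $B$ is a tensor product over pairs. Each $B\mathcal G_bB^{-1}$ acts on at most four qubits, so ordinary four-qubit GST determines every prediction.

General crosstalk destroys this factorization. A direct perturbation bound for Eq. (4) is also of no use: independent readout flips of probability $p$ already give $\|F_0^{-1}\|_\diamond\ge(1-2p)^{-n}$. Three lemmas overcome these obstacles.

For a family $K=(K_S)$ of maps on nonempty sets $S$, define

$$
\Xi_W[K]=\sum_{\{S_1,\dots,S_j\}}K_{S_1}\cdots K_{S_j}.
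$$

The sum runs over families of pairwise disjoint subsets of $W$, and the empty family contributes $1$.

Let $\mathcal V_b=(\bigotimes_{v\in b}B_v)\,\mathcal G_b\,(\bigotimes_{v\in b}A_v)$ and $\mathcal V_S=\bigotimes_{b\subseteq S}\mathcal V_b$. These unknown maps are used only in the analysis. Put $\kappa_b=c_b\mathcal V_b^{-1}-1$ for a block, and $\kappa_S=c_S\mathcal V_S^{-1}$ for a patch with several blocks. Set $\kappa_S=0$ if $S$ is not a patch. Define $\hat\kappa$ from $\hat c$ in the same way. Then

$$
F^S_\ell=\Xi_S[\kappa]\,\mathcal V_S,\qquad \hat F_\ell=\Xi_V[\hat\kappa]\,\mathcal V_V . \tag{6}
$$

The first two lemmas are proved in the Appendix. They hold for every $\eta$-weak device, layer, and qubit $v$, and for both designs.

**Lemma 1 (decay).** $\displaystyle\sum_{S\ni v}(w/\lambda)^{h(S)}|\kappa_S|\le1$.

**Lemma 2 (estimation).** If the data are $\alpha$-accurate and $J^k\alpha\le1/2$, then

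$$
\sum_{S\ni v,\ h(S)\le k}w^{|S|}|\hat\kappa_S-\kappa_S|\le J^k\alpha .
$$

The third lemma controls inverses. Call $K$ *admissible* if $\sum_{S\ni v}(w/2)^{|S|}|K_S|\le1/2$ for all $v$.

**Lemma 3 (local ratios).** Let $K$ be admissible and $1\le z\le w/4$. Every $\Xi_W=\Xi_W[K]$ is invertible, and the following hold.

(a) For $S\subseteq W$, the maps $\Xi_W\Xi_{W\setminus S}^{-1}$ and $\Xi_{W\setminus S}^{-1}\Xi_W$, and their inverses, have $|\cdot|_z\le2^{|S|}$.

(b) For every map $O$, $\;|\Xi_W^{\pm1}O\,\Xi_W^{\mp1}|_z\le|O|_{4z}$.

*Proof.* We prove invertibility and (a) by induction on $|W|$, starting from $\Xi_\emptyset=1$. For $v\in W$, separate the families according to which set, if any, contains $v$. This gives

$$
R_{W,v}:=\Xi_W\Xi_{W\setminus v}^{-1}=1+\sum_{v\in S\subseteq W}K_S\,\Xi_{W\setminus S}\Xi_{W\setminus v}^{-1}. \tag{7}
$$

By induction, the sum has norm at most $\sum_{S\ni v}z^{|S|}|K_S|2^{|S|-1}\le1/4$. Thus $R_{W,v}$ is invertible and $|R_{W,v}^{\pm1}|_z\le2$. Since $K_S$ commutes with $\Xi_{W\setminus S}$, the same argument applies to $\Xi_{W\setminus v}^{-1}\Xi_W$. Removing the vertices of $S$ one at a time proves (a).

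For (b), it suffices to take $O(\rho)=P\rho Q$, with support $S$. This map commutes with $\Xi_{W\setminus S}$, so

$$
\Xi_WO\,\Xi_W^{-1}=(\Xi_W\Xi_{W\setminus S}^{-1})\,O\,(\Xi_W\Xi_{W\setminus S}^{-1})^{-1}.
$$

By (a), its norm is at most $4^{|S|}z^{|S|}=|O|_{4z}$. The opposite conjugation uses the other ratio in (a). ∎

Lemmas 1 and 3 and Eq. (6) show that $F_0$ is invertible, and hence so are $A$ and $B$.

The map $B$ is itself the map $F_0$ of the same device with perfect preparation. Therefore $B=\Xi_V[\kappa^B]\bigotimes_vB_v$ for an admissible family $\kappa^B$. Conjugation by $\bigotimes_vB_v$ costs at most $\mu^2$ per qubit in the support. Lemma 3(b) with $z=\mu^2$ then gives

$$
\|B^{-1}OB\|_\diamond\le|O|_{4\mu^2}. \tag{8}
$$

Equation (8) replaces the exponential condition number with a bound independent of $n$.

## III. Analytical Results

### A. Extrapolation from small circuits

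**Proposition.** For an $\eta$-weak device and $\alpha$-accurate data with $J^k\alpha\le1/2$, every circuit of depth $D$ satisfies

$$
\|\hat p_C-p_C\|_1\le\exp\!\big[2nD(J^k\alpha+\lambda^k)\big]-1 .
$$

*Proof.* Fix a layer. By Lemmas 1 and 2, both $\kappa$ and $\hat\kappa$ are admissible, and

$$
\sum_Sw^{|S|}|\hat\kappa_S-\kappa_S|\le n(J^k\alpha+\lambda^k)=:\xi .
$$

The term $\lambda^k$ bounds the discarded cumulants at each vertex.

For $s\in[0,1]$, the family $\kappa+s(\hat\kappa-\kappa)$ is admissible by convexity. Write $\Xi_W(s)$ for the corresponding maps. Differentiation gives

$$
\frac{d\,\Xi_V}{ds}=M(s)\,\Xi_V,\qquad
M(s)=\sum_S(\hat\kappa_S-\kappa_S)\,\Xi_{V\setminus S}(s)\,\Xi_V(s)^{-1}.
$$

Lemma 3(a) yields $|M|_{4\mu^2}\le\sum_S(8\mu^2)^{|S|}|\hat\kappa_S-\kappa_S|\le\xi$. By Eq. (8), $\|B^{-1}MB\|_\diamond\le\xi$.

The map $T(s)=B^{-1}\Xi_V(s)\Xi_V(0)^{-1}B$ solves $dT/ds=(B^{-1}MB)T$ with $T(0)=1$. Writing $T_\ell=T(1)$, we obtain

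$$
\hat F_\ell=B\,T_\ell\Lambda_\ell A,\qquad \|T_\ell^{\pm1}-1\|_\diamond\le e^\xi-1 . \tag{9}
$$

Substitution into Eq. (4) cancels all interior factors of $A$ and $B$:

$$
\hat p_C(y)=\langle y|B\,T_{\ell_D}\Lambda_{\ell_D}T_0^{-1}\cdots T_0^{-1}T_{\ell_1}\Lambda_{\ell_1}A(\rho_0)|y\rangle .
$$

This is the true experiment with $2D-1$ maps inserted, each close to the identity. Expand each inserted map around $1$. Every $\Lambda_\ell$ has diamond norm one, and $A(\rho_0)$ is a state. The final state therefore changes by at most $e^{(2D-1)\xi}-1$ in trace norm. Equation (3) completes the proof. ∎

**Theorem 1 (extrapolation).** Consider two $\eta$-weak devices or models with the same graph and gate labels, and let $k\ge2$. Suppose that their outcome distributions on each patch of span at most $k$, in the small-circuit design, differ by at most $\varepsilon_k$ in Hellinger distance. Then every $n$-qubit circuit of depth $D$ satisfies

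$$
D_H^2(p_C,p'_C)\le D_{TV}(p_C,p'_C)\le6nD\,\big(J^k\varepsilon_k+\lambda^k\big). \tag{10}
$$

*Proof.* We may assume that the right side is at most one. Build $\hat p_C$ from the exact tables of the first model. These data are $0$-accurate for that model. They are $3\varepsilon_k$-accurate for the second, because means of $\pm1$ variables differ by at most $2D_{TV}\le2\sqrt2D_H$.

Apply the Proposition to both models and use $e^u-1\le2u$ for $0\le u\le1$. The triangle inequality gives

$$
\|p_C-p_C'\|_1\le4nD\lambda^k+4nD(3J^k\varepsilon_k+\lambda^k),
$$

which implies Eq. (10). ∎

The theorem needs no identifiability assumption, so the two models may have different parameters. It also allows the total noise in the circuit to be arbitrarily large.

### B. Training efficiency

Equation (5) defines $\hat F_\ell$ through exponentially many terms. The next lemma, proved in the Appendix, converts it into a short circuit of explicit maps. Time is counted in arithmetic operations.

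**Lemma 4 (explicit form).** Suppose that the data are $(\lambda/J)^k$-accurate. For any layer, one can compute in time $ne^{O(k)}$ maps $\tilde F_\ell$ and $\tilde F_0^{-}$ such that

$$
\tilde F_\ell=BT'B^{-1}\hat F_\ell,\qquad \tilde F_0^-=\hat F_0^{-1}BT''B^{-1},
$$

where $T'$ and $T''$ lie within $e^{2n\lambda^k}-1$ of the identity in diamond norm. Each of the two maps is a product of one map per block and $n$ corrections. Each correction is a sum of $e^{O(k)}$ terms acting on at most $2k$ qubits. The constants in the exponents depend only on $\Delta$.

**Theorem 2 (learning).** Let $0<\varepsilon,\delta<1/2$, and put

$$
x=\frac{nD}{\varepsilon},\qquad k=1+\Big\lceil\frac{\ln16x}{\ln(1/\lambda)}\Big\rceil,\qquad \sigma=\frac{c}{\ln(1/\eta)},
$$

where $c$ is a sufficiently large constant depending only on $\Delta,q,\mu$. For any $\eta$-weak device,

$$
N=O\big(x^{2+\sigma}\ln(x/\delta)\big)
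$$

shots of the random design yield, with probability at least $1-\delta$, a model whose error is $D_{TV}\le\varepsilon$ simultaneously for all circuits of depth at most $D$.

The same holds with $O(nN)$ shots of the small-circuit design, each involving at most $k$ qubits. Training takes time $O(nN)$. Any layer of the model can then be written in the form of Lemma 4 in time $O(nx^\sigma)$. The implied constants depend only on $\Delta,q,\mu,\eta$.

*Proof.* Set $\alpha=(\lambda/J)^k$, and first suppose that the data are $\alpha$-accurate. Use $\tilde F_\ell$ and $\tilde F_0^-$ in Eq. (4), and call the result $\tilde p_C$. Equation (9) holds with $\xi=2n\lambda^k$, and Lemma 4 adds one more inserted map per factor. The argument of the Proposition gives

$$
\|\tilde p_C-p_C\|_1\le e^{8nD\lambda^k}-1\le e^{\varepsilon/2}-1\le\varepsilon .
$$

The vector $\tilde p_C$ is real, since all maps involved preserve Hermiticity. Setting its negative entries to zero does not increase the error. Normalizing changes it by at most another $\varepsilon$ in $\ell_1$ norm, so $D_{TV}\le\varepsilon$. This deterministic argument covers all circuits at once.

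It remains to obtain accurate data. There are at most $E=2n(2e\Delta)^k(16q)^k$ table entries. In the random design, choose a physical or virtual layer with equal probability. Each entry is then the mean of a $\pm1$ variable conditioned on an event of probability at least $(12q)^{-k}/2$.

Apply a Chernoff bound to the number of selected shots, Hoeffding's inequality to their mean, and a union bound over entries. These show that

$$
O\big((12q)^k\alpha^{-2}\ln(E/\delta)\big)=O\big(\lambda^{-2k}(12qJ^2)^k\ln(x/\delta)\big)
$$

shots suffice. The small-circuit design needs $O(E\alpha^{-2}\ln(E/\delta))$ shots.

Finally, $\lambda^{-2k}=O(x^2)$. For any constant $C_0\ge1$, we also have $C_0^k=O(x^{\ln C_0/\ln(1/\lambda)})$. Processing a shot takes time $ne^{O(k)}$ in the random design and $e^{O(k)}$ in the small-circuit design. All claimed costs follow for large enough $c$. ∎

Replacing $\varepsilon$ by $\varepsilon^2$ gives the same guarantee in Hellinger distance.

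### C. Lower bounds on width and data

**Theorem 3 (optimality).** Fix $0<\eta\le1/2$ and $\mu\ge4$. Consider a line of $n\ge3$ qubits with gates $H$, $X$, $SX$, $SX^\dagger$, CNOT, and virtual rotations. Let $\varepsilon\le1/4$ and $D\ge8n$. Suppose that $x=nD/\varepsilon$ is sufficiently large in terms of $\eta$, and that $x\le\eta^{-2n}$.

Suppose a possibly adaptive protocol predicts all circuits of depth at most $D$ within $D_{TV}\le\varepsilon$, with probability at least $2/3$, on every $\eta$-weak device.

(a) It must be allowed to apply non-idle gates simultaneously to at least $k_*=\lfloor\ln x/(2\ln(1/\eta))\rfloor$ qubits.

(b) If it uses at most $N$ shots of circuits of depth at most $L$, then

$$
NL^2=\Omega\big(x^{2+1/(6\ln(1/\eta))}\big).
$$

*Proof.* **The devices.** Choose $m=\lfloor n/k_*\rfloor$ disjoint segments of $k_*$ consecutive qubits. Set

$$
m'=\lceil m/10\rceil,\qquad r=\lceil D/4\rceil,\qquad \theta=\frac{4\varepsilon}{rm'} .
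$$

Since $m\ge n/(2k_*)$, for large $x$ we have $\theta\le320k_*/x\le x^{-1/2}\le\eta^{k_*}$.

A *pattern* applies $SX$ to the first qubit of a segment and $SX$ or $SX^\dagger$ to each of the others. There are $2^{k_*-1}$ patterns. Assign a sign $s_{j,g}=\pm1$ to every segment $j$ and pattern $g$.

Whenever a layer applies $g$ to segment $j$, device $s$ follows it with $e^{-is_{j,g}\theta Y/2}$ on the first qubit of that segment. Everything else is perfect. The generator has diamond norm at most $\theta$ and depends only on the gates in the segment. The device is therefore $\eta$-weak.

**Separation.** Suppose $s$ and $s'$ differ in at least $m'$ segments. Select exactly $m'$ of these, and one differing pattern in each. Run the following circuit.

1. Prepare $(|y\rangle+|\bar y\rangle)/\sqrt2$, where $\bar y$ is the bitwise complement of $y$. Use $H$, a CNOT chain, and one layer of $X$ gates.
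2. Repeat $r$ times: apply the selected patterns in one layer, then their inverses in the next.
3. Undo the $X$ gates and the CNOT chain. Apply a $\pi/2$ rotation about $Z$ and then $H$ to the first qubit of the line.

The depth is $2n+3+2r\le D$. Errors occur only in the first layer of each repetition, since the inverse of a pattern starts with $SX^\dagger$. Each repetition thus rotates the first qubit of each selected segment by $\pm\theta$ about $Z$.

Choose $y$ so that these phases add for device $s$. The relative phase of the two branches is then $rm'\theta=4\varepsilon$ for $s$ and $-4\varepsilon$ for $s'$. The output distributions differ by $\sin4\varepsilon>2\varepsilon$. No set of predictions is therefore $\varepsilon$-accurate for both devices.

The devices with all signs $+1$ and all signs $-1$ give identical data unless some layer drives a whole segment. This proves (a).

**Number of shots.** From the protocol's output, select any $\hat s$ for which its predictions are $\varepsilon$-accurate, or an arbitrary $\hat s$ if there is none. On success, $\hat s$ differs from $s$ in fewer than $m/10$ segments. The expected fraction of wrong signs is thus at most $\frac13+\frac23\cdot\frac1{10}=\frac25$.

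Now let $s,s'$ differ only at $(j,g)$. If a circuit applies this pattern $t\le L$ times, its two final state vectors differ in norm by at most $t\theta$. The classical overlap $\sum_y\sqrt{p_yp'_y}$ is at least the modulus of their inner product. It is therefore at least $1-tL\theta^2/2$.

Stop the protocol before any shot that would bring the total number of uses of $(j,g)$ above $\tau=1/(400L\theta^2)$. If it stops early, let it guess that sign arbitrarily. Fix its internal randomness. Induction over the resulting decision tree shows that the two stopped transcripts have overlap at least $1-\tau L\theta^2/2$.

Their total variation distance is then at most $\sqrt{\tau L\theta^2}=1/20$. Averaged over the two devices, the stopped protocol gets this sign wrong with probability at least $19/40$.

In any run, the patterns of one segment are used at most $NL$ times in total. Stopping thus affects at most a fraction $NL/(2^{k_*-1}\tau)$ of them. Averaging over uniform $s$ and over $(j,g)$ gives

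$$
\frac25\ge\frac{19}{40}-\frac{NL}{2^{k_*-1}\tau}.
$$

Hence $NL^2=\Omega(2^{k_*}\theta^{-2})=\Omega(2^{k_*}x^2/k_*^2)=\Omega(2^{k_*/2}x^2)$. Since $(\ln2)/4>1/6$, part (b) follows. ∎

Fix $\eta$ below the threshold and take constant-depth training circuits. In the regime of Theorem 3, the optimal number of shots is then

$$
(nD/\varepsilon)^{\,2+\Theta(1/\ln(1/\eta))}.
$$

### D. Application-aware noise characterization

Reference [1] fits separate parameters for each algorithm family and asks how well a model can transfer between families. For $\eta$-weak devices, Theorem 2 shows that one model serves all of them.

Specialization can still reduce the training set. For a given circuit, the proof of Theorem 1 uses only patches of its own physical layers and of virtual layers, including the empty one. A variational algorithm with a fixed layout therefore needs only those tables, whatever its $Z$-rotation angles.

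Equation (10) also applies however a model was obtained. A fit found by Bayesian optimization can be certified on large circuits from its error on these patches. The fit and the device must both be $\eta$-weak, but the device need not belong to the fitted family.

## IV. Discussion and Conclusion

We have proved that circuits of logarithmic width and a single layer determine, to any inverse-polynomial accuracy, the output of all polynomial-size circuits on a processor with weak crosstalk. The model is learned with polynomial resources, without Pauli twirling, trusted operations, or nonlinear optimization.

The result has several limits.

- The constants are not optimized, and the proved crosstalk threshold lies many orders of magnitude below the levels in existing hardware. The theorems establish scaling laws. We report no experiments and make no numerical comparison with the data of Ref. [1].
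- The learned maps represent the device up to a similarity transformation and need not be completely positive. Evaluating a prediction remains a circuit simulation, with exponential cost in general.
- The noise is stationary and Markovian between layers, and leakage is excluded.
- The data must cover the relevant local settings. Arbitrary application data cannot always do this, as the unused patterns in Theorem 3 show.

The upper bounds use Eq. (2) only through Lemma 1, so sharper cumulant estimates would directly raise the threshold. It remains open whether a completely positive model can be found in polynomial time. The lower bounds use weak crosstalk of growing range, which also leaves open whether constant-width training suffices when the range is strictly bounded.

## Appendix: Technical details

### 1. Tables and the patch algebra

The basis dual to $\rho_0,\rho_1,\rho_+,\rho_{+i}$ is

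$$
\tfrac12(I+Z-X-Y),\quad \tfrac12(I-Z-X-Y),\quad X,\quad Y .
$$

The absolute values of its Pauli coefficients sum to 6. For single-qubit Paulis $P,Q$, the map $\rho\mapsto\operatorname{Tr}[Q\rho]P/2=\frac14\sum_RPRQ\rho R$ has norm one, where $R$ runs over the four Paulis. There are four choices of $P$, and $|\mathcal V_S^{-1}|\le\mu^{3|S|}$. A map $O$ on a patch $S$ whose table entries have modulus at most $t$ therefore satisfies

$$
|O\,\mathcal V_S^{-1}|\le(24\mu^3)^{|S|}\,t. \tag{A1}
$$

Fix a layer $\ell$. Let $\mathfrak A$ be the direct sum, over all patches $S$ including $\emptyset$, of the spaces of maps on $S$. Multiply components on disjoint patches by tensoring them, and let products of overlapping components vanish. With $\|y\|=\sum_S|y_S|$, this is a commutative normed algebra. Elements with $y_\emptyset=0$ are nilpotent.

Put $y[S]=\sum_{T\subseteq S}y_T$, regarded as a map on $S$. Möbius inversion over blocks gives $y_S=\sum_{T\subseteq S}\pm y[T]$. We may thus define $\mathsf m\in\mathfrak A$ by $\mathsf m[S]=F_\ell^S\mathcal V_S^{-1}$. Since $(e^\kappa)[S]=\Xi_S[\kappa]$, Eq. (6) says that

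$$
\kappa=\log\mathsf m .
$$

### 2. Proof of Lemma 1

**Factorization.** Consider a table entry of a patch $S$, initially with all settings fixed. Expand the crosstalk maps of the three stages in Dyson series. Each term is specified by finitely many insertions $\mathcal L_W(t)$.

The *footprint* of an insertion is the union of the blocks of $\ell$ that meet $W$ or a neighbor of $W$. It is connected and has at most $(2\Delta+2)|W|$ qubits. It contains every executed gate touching $W$, as well as all labels that determine those gates.

Group the insertions into connected components according to overlap of footprints. The union $\gamma$ of the footprints in one component is a connected patch, which we call a *polymer*. The polymers of a Dyson term are disjoint.

Gates that touch neither $S$ nor an insertion can be deleted, because they preserve the trace and their qubits are discarded. Every remaining gate lies within one polymer, or is a block of $S$ outside all polymers. The baseline inputs and observables are products. The Dyson term therefore factorizes over the polymers and the remaining blocks of $S$.

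Each remaining block contributes the table of $\mathcal V_b$. The factor of a polymer $\gamma$ depends only on settings in $\gamma$. Averaging the independent settings outside $S$ thus preserves the factorization. Insertions in different polymers commute, so their time integrals factorize as well. We obtain

$$
\mathsf m[S]=\sum_\Gamma\prod_{\gamma\in\Gamma}f_\gamma(S\cap\gamma), \tag{A2}
$$

where $\Gamma$ runs over families of disjoint polymers. Here $f_\gamma(T)$ is the map on $T$ whose table sums the averaged single-component terms with union $\gamma$, multiplied on the right by $\mathcal V_T^{-1}$. We have $f_\gamma(\emptyset)=0$, because the last insertion in $\gamma$ has traceless output.

**Weights.** A term with insertions on $W_1,\dots,W_j$ has table entries of modulus at most $\prod_i\eta^{|W_i|}$. Its ordered times range over at most three unit intervals. Recall that $\eta=\zeta^{2\Delta+2}/(4e\Delta)$ with $\zeta\le1$, and that $(2\Delta+2)\sum_i|W_i|\ge|\gamma|$. The total for $\gamma$ is therefore at most

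$$
\zeta^{|\gamma|}\exp\Big(3\sum_{W\subseteq\gamma}(4e\Delta)^{-|W|}\Big)
\le\zeta^{|\gamma|}\exp\Big(3|\gamma|\sum_{j\ge1}4^{-j}\Big)=(e\zeta)^{|\gamma|},
$$

where $W$ is connected. Equation (A1) gives $|f_\gamma(T)|\le(24e\mu^3\zeta)^{|\gamma|}$.

Define $\omega_\gamma\in\mathfrak A$ by $\omega_\gamma[S]=f_\gamma(S\cap\gamma)$. Its components lie on nonempty patches inside $\gamma$. Their Möbius expansions have at most $3^{|\gamma|}$ terms in total. Together with Eq. (A2), this gives

$$
\mathsf m=\sum_\Gamma\prod_{\gamma\in\Gamma}\omega_\gamma,\qquad \|\omega_\gamma\|\le(72e\mu^3\zeta)^{|\gamma|}. \tag{A3}
$$

**Cluster expansion.** We use the following standard result [16, Proposition 5.3 and Theorem 5.4]. As a formal series in commuting variables,

$$
\log\sum_\Gamma\prod_{\gamma\in\Gamma}\omega_\gamma
=\sum_{j\ge1}\sum_{\gamma_1,\dots,\gamma_j}\varphi_j(\gamma_1,\dots,\gamma_j)\prod_i\omega_{\gamma_i}.
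$$

The coefficients $\varphi_j$ are symmetric, and they vanish unless the intersection graph of the polymers is connected. Suppose that numbers $u_\gamma\ge0$ obey $\sum_{\gamma\cap\gamma'\ne\emptyset}u_\gamma e^{|\gamma|}\le|\gamma'|$ for every polymer $\gamma'$. Then, for every $\gamma_1$,

$$
\sum_{j\ge1}j\sum_{\gamma_2,\dots,\gamma_j}|\varphi_j(\gamma_1,\dots,\gamma_j)|\prod_{i\ge2}u_{\gamma_i}\le e^{|\gamma_1|}. \tag{A4}
$$

The formal identity applies in $\mathfrak A$ by nilpotency. Take $u_\gamma=(w/\lambda)^{|\gamma|}\|\omega_\gamma\|$. Since $144e^3\cdot256<10^6$, Eq. (A3) gives $u_\gamma e^{|\gamma|}\le(2e\Delta)^{-|\gamma|}$. Hence $\sum_{\gamma\ni v}u_\gamma e^{|\gamma|}\le1$, which implies the hypothesis of Eq. (A4).

A cluster contributes to $\kappa_S$ only if its connected union contains $S$. In that case $h(S)\le\sum_i|\gamma_i|$. If $v\in S$, at least one of its $j$ polymers contains $v$. By symmetry and Eq. (A4),

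$$
\sum_{S\ni v}(w/\lambda)^{h(S)}|\kappa_S|\le\sum_{\gamma_1\ni v}u_{\gamma_1}e^{|\gamma_1|}\le1 .\qquad∎
$$

### 3. Proof of Lemma 2

Fix $S$ with $h(S)\le k$, and discard all components of $\mathfrak A$ not contained in $S$. This restriction is an algebra homomorphism. Define $\hat{\mathsf m}$ from the estimated tables, so that $\hat\kappa=\log\hat{\mathsf m}$ on $S$.

Equation (A1), with the factor $3^{|T|}$ for angle interpolation, gives $|\hat{\mathsf m}[T]-\mathsf m[T]|\le(72\mu^3)^{|T|}\alpha$. Möbius inversion and Lemma 1 then yield

$$
\|\hat{\mathsf m}-\mathsf m\|\le(72\mu^3+2)^k\alpha,\qquad \|\mathsf m^{-1}\|\le e^{\|\kappa\|}\le e^{k\lambda/w}.
$$

Thus $y=\mathsf m^{-1}(\hat{\mathsf m}-\mathsf m)$ has $\|y\|\le(75\mu^3)^k\alpha\le1/2$. By commutativity, $\hat\kappa-\kappa=\log(1+y)$, so

$$
|\hat\kappa_S-\kappa_S|\le2(75\mu^3)^k\alpha .
$$

There are at most $(2e\Delta)^k$ such patches containing $v$. The claim follows from $2(2e\Delta\cdot w\cdot75\mu^3)^k\le J^k$. ∎

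### 4. Proof of Lemma 4

**Product form.** Lemmas 1 and 2 give $|\hat\kappa_b|\le1/2$, so each $\hat c_b=(1+\hat\kappa_b)\mathcal V_b$ is invertible. For patches with several blocks, set

$$
K_S=\hat c_S\bigotimes_{b\subseteq S}\hat c_b^{-1}=\hat\kappa_S\bigotimes_{b\subseteq S}(1+\hat\kappa_b)^{-1},
$$

and set $K_S=0$ otherwise. These maps are computable from the data. They satisfy $|K_S|\le2^{|S|}|\hat\kappa_S|$ and $\hat F_\ell=\Xi_V[K]\bigotimes_b\hat c_b$.

Replace $K_S$ by $u^{h(S)}K_S$, with a complex variable $u$. For $|u|\le1/(4\lambda)$, Lemmas 1 and 2 give

$$
\sum_{S\ni v}(w/2)^{|S|}|u|^{h(S)}|K_S|\le\tfrac14+(4\lambda)^{-k}\lambda^k\le\tfrac12 .
$$

The family is therefore admissible throughout this disk.

Number the qubits, and write $\Xi_j=\Xi_{\{1,\dots,j\}}$ and $R_j=\Xi_j\Xi_{j-1}^{-1}$. Then $\Xi_V=R_n\cdots R_1$. By Lemma 3, the maps $R_j(u)^{\pm1}$ are analytic on the disk, with $|R_j(u)^{\pm1}|_{w/4}\le2$.

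Let $\tilde R_j^\pm$ be their Taylor polynomials of degree $2k$, evaluated at $u=1$. Cauchy's estimate and $\lambda\le1/16$ give

$$
|\tilde R_j^\pm-R_j^{\pm1}|_{w/4}\le2\sum_{i>2k}(4\lambda)^i\le\lambda^k .
$$

Using the data of the respective layers, define

$$
\tilde F_\ell=\tilde R_n^+\cdots\tilde R_1^+\bigotimes_b\hat c_b,\qquad
\tilde F_0^-=\Big(\bigotimes_v\hat c_v^{-1}\Big)\tilde R_1^-\cdots\tilde R_n^- .
$$

**Error.** Write $\tilde R_j^+=R_j(1+e_j)$, so that $|e_j|_{w/4}\le2\lambda^k$. Telescoping gives

$$
\tilde R_n^+\cdots\tilde R_1^+=\Xi_V\prod_{j=n}^{1}\big(1+\Xi_{j-1}^{-1}e_j\Xi_{j-1}\big)=BT'B^{-1}\Xi_V,
$$

where

$$
T'=\prod_{j=n}^1\big(1+B^{-1}\Xi_V\Xi_{j-1}^{-1}e_j\Xi_{j-1}\Xi_V^{-1}B\big).
$$

Apply Eq. (8) once and Lemma 3(b) twice. Each factor of $T'$ is then within $|e_j|_{64\mu^2}\le2\lambda^k$ of the identity in diamond norm. This proves the bound on $T'$.

For the inverse, write $\tilde R_j^-=(1+e_j')R_j^{-1}$, again with $|e_j'|_{w/4}\le2\lambda^k$. Then

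$$
\tilde R_1^-\cdots\tilde R_n^-=\Big[\prod_{j=1}^n\big(1+\Xi_{j-1}^{-1}e_j'\Xi_{j-1}\big)\Big]\Xi_V^{-1}=\Xi_V^{-1}BT''B^{-1},
$$

and the same three conjugations bound $T''$.

**Running time.** In Eq. (7), the ratio multiplying $K_S$ is a product of $|S|-1$ inverses $R_{W',v'}^{-1}$ with smaller $W'$. Expand each inverse as $\sum_{i\ge0}(1-R_{W',v'})^i$ and iterate. This expresses $R_{W,v}^{\pm1}$ as a formal series of signed products of the $K_S$. A product of degree $i$ in $u$ acts on at most $i$ qubits.

To count the products, replace every $K_S$ by one, every sign by plus, and $u$ by $1/(16e\Delta)$. By induction on $|W|$, the resulting value of $R_{W,v}-1$ is at most $1/2$. Indeed, each inverse then has value at most 2, and

$$
\sum_{h\ge1}(2e\Delta)^h(16e\Delta)^{-h}2^h=\tfrac13 .
$$

There are consequently at most $2(16e\Delta)^i$ products of degree $i$.

Let $t(i)$ be the time needed to list them through degree $i$. For each span $h\le i$, the recursion needs at most $h(2e\Delta)^h$ lists through degree $i-h$. Combining the lists takes $e^{O(i)}$ operations. Hence

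$$
t(i)\le e^{O(i)}+\sum_{h=1}^ih(2e\Delta)^h\,t(i-h),
$$

which gives $t(i)=e^{O(i)}$. Evaluating each product also takes time $e^{O(i)}$. Taking $i=2k$ for each of the $n$ ratios proves the claim. ∎
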